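\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}{Problem}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\DeclareMathOperator{\dist}{dist}

\title{Coloring unit disk graphs below the factor three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1991 Peeters showed that a greedy algorithm colors every unit disk graph with at most $3\omega-2$ colors. It is a longstanding problem whether the constant $3$ can be lowered, either as an approximation ratio or as a bound on $\chi/\omega$. We lower it in both senses and prove a complementary hardness result.
\begin{enumerate}
\item A deterministic polynomial-time algorithm colors every unit disk graph with $2.1\chi+O(1)$ colors, without being given the disks. This also yields an absolute approximation ratio below $3$.
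\item Every unit disk graph satisfies $\chi\le 2.87\omega+O(1)$.
\item Unless $\mathrm P=\mathrm{NP}$, coloring unit disk graphs has no asymptotic approximation scheme.
\end{enumerate}
For disks of arbitrary radii we reduce the approximation ratio from $5$ to $4$, and to $2.61$ at the price of $O(\log n)$ further colors.

\medskip
\noindent{\it Key words and phrases}: unit disk graph, chromatic number, fractional coloring, approximation algorithm

\smallskip
\noindent{\it AMS subject classifications}: 05C15, 05C62, 68W25
\end{abstract}

\section{Introduction}
\subsection{Overview}
A \emph{disk graph} has a finite family of closed disks in the plane as its vertices, two of them being adjacent when they meet. It is a \emph{unit disk graph} if all radii are equal. After scaling, we may then regard the vertices as points, adjacent when their distance is at most $1$. Coloring these graphs is the basic model of frequency assignment.

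Clark, Colbourn and Johnson~\cite{CCJ} proved that $3$-colorability of unit disk graphs is NP-complete. Peeters~\cite{Pee} observed that coloring the points greedily from left to right takes at most $3\omega(G)-2$ colors, and is therefore a $3$-approximation. The same factor was obtained by Marathe, Breu, Hunt, Ravi and Rosenkrantz~\cite{MBHRR}, and through a decomposition into strips by Gr\"af, Stumpf and Wei{\ss}enfels~\cite{GSW}. This left the following problem, for which we refer to the survey~\cite{EF} and the more recent discussion in~\cite{EJM}.

\begin{problem}\label{prob}
Is there a constant $\delta>0$ such that
\begin{enumerate}
\item[\textup{(1)}] every unit disk graph $G$ can be colored in polynomial time with at most $(3-\delta)\chi(G)$ colors?
\item[\textup{(2)}] every unit disk graph $G$ satisfies $\chi(G)\le(3-\delta)\omega(G)$?
\end{enumerate}
\end{problem}

To our knowledge both parts have remained open. The hardness of $3$-colorability excludes ratios below $4/3$, but it says nothing about graphs of large chromatic number. Malesi\'nska, Piskorz and Wei{\ss}enfels~\cite{MPW} showed that $\chi/\omega$ can approach $3/2$ for large $\omega$. The closest positive result is due to Gerke and McDiarmid~\cite{GM}, who proved that the \emph{fractional} chromatic number satisfies $\chi_f(G)\le(1+2/\sqrt3)\,\omega(G)$.

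One would like to round their fractional coloring by removing random color classes and following the clique number of what is left. However, the clique number does not scale under sampling. A regular $2m$-gon of diameter slightly above $1$ has clique number $m$, while a random subset of density $p$ has clique number about $(2p-p^2)m$.

We follow a different quantity, suggested by the work of Cheng, Huang, Rong and Xu~\cite{CHRX} on hitting all maximum independent sets. Their framework~\cite[Section~3]{CHRX} greedily selects a sequence of maximum independent sets, each covering much that is new. It then sums a bound on the number of edges between two independent sets over this sequence, and so finds vertices of small degree. For disk graphs, the bound comes from the fact that a disk meets at most five larger members of any independent set. We apply this scheme to coloring and use the same bound a second time. Removing one independent set changes the relevant degrees by only a constant, so all of them can be made to fall at their average rate. At first this rate is about three per color spent.

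\subsection{Our contributions}
Our main result answers Problem~\ref{prob}(1). Note that $1+\ln3<2.1$.

\begin{theorem}\label{thm:approx}
For every $\varepsilon>0$ there are a constant $C$ and a deterministic polynomial-time algorithm that colors every unit disk graph $G$ with at most
\[
(1+\ln 3+\varepsilon)\,\chi_f(G)+C
\]
colors. The algorithm needs no geometric representation. Consequently, for some $\delta>0$, coloring unit disk graphs has a polynomial-time $(3-\delta)$-approximation.
\end{theorem}

Together with the bound of Gerke and McDiarmid, the same method answers Problem~\ref{prob}(2).

\begin{theorem}\label{thm:omega}
Every unit disk graph $G$ satisfies $\chi(G)\le2.87\,\omega(G)+O(1)$. Consequently $\chi(G)\le(3-\delta)\omega(G)$ for an absolute constant $\delta>0$.
\end{theorem}

Our additive constants are large, so in both theorems $\delta$ is small. The substantial gain is for graphs that need many colors.

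For general disk graphs, the best approximation ratio we are aware of is $5$; see~\cite{EF,MPW}.

\begin{theorem}\label{thm:disk}
Let $G$ be an $n$-vertex disk graph with at least one edge.
\begin{enumerate}
\item[\textup{(1)}] One can color $G$ in polynomial time with at most $4\chi(G)-4$ colors.
\item[\textup{(2)}] Given the disks, one can color $G$ in polynomial time with at most $2.61\,\chi(G)+O(\log n)$ colors.
\end{enumerate}
\end{theorem}

The fractional chromatic number of a unit disk graph can be approximated arbitrarily well (Lemmas~\ref{lem:mwis} and~\ref{lem:cover}). One might therefore hope to replace $1+\ln3$ by $1$ in Theorem~\ref{thm:approx}. Our last result rules this out.

\begin{theorem}\label{thm:hard}
There is a constant $\gamma>0$ for which the following is NP-hard: given a unit disk graph $G$ with a representation and an integer $K$, distinguish $\chi(G)=K$ from $\chi(G)>(1+\gamma)K$. This remains true when $K$ exceeds any fixed bound. Hence, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm colors all unit disk graphs with $(1+\gamma/2)\chi(G)+O(1)$ colors.
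\end{theorem}

Several other ideas are borrowed. Rounding part of a fractional solution and then finishing with a $\rho$-approximation, for a ratio of $1+\ln\rho$, is the method of Bansal, Caprara and Sviridenko~\cite{BCS} for multidimensional bin packing. Our decomposition into clusters derandomizes the ball carving of Linial and Saks~\cite{LS}. The network in Section~\ref{sec:hard} is modeled on the reduction of Even, Itai and Shamir~\cite{EIS}, and the idea of sending colors around a cycle goes back to the hardness proof for coloring circular arcs~\cite{GJMP}.

\medskip
\noindent{\bf Structure of this paper.} Section~\ref{sec:warm} collects the tools and proves Theorem~\ref{thm:disk}(1). Section~\ref{sec:frame} proves a general rounding theorem and deduces the other upper bounds. Theorem~\ref{thm:hard} is proved in Section~\ref{sec:hard}. Further applications and questions appear in Section~\ref{sec:end}.

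\medskip
\noindent{\bf Notations.} We write $\dist$ for graph distance, $B_r(v)=\{u:\dist(u,v)\le r\}$ and $N[v]=B_1(v)$. Two vertex sets are \emph{anticomplete} if they are disjoint and no edge joins them.

A \emph{cover of ratio $k$} is a list of $N$ independent sets such that every vertex lies in at least $N/k$ of them. The least possible ratio is $\chi_f(G)$, and $\omega(G)\le\chi_f(G)\le\chi(G)$.

Given a linear order on $V(G)$, let $N^-(v)$ be the set of neighbors of $v$ that precede it. The order is \emph{$d$-sparse} if $|N^-(v)\cap I|\le d$ for every vertex $v$ and every independent set $I$. Graphs with such an order are also called inductively $d$-independent~\cite{YB}. Finally, $G$ has \emph{growth exponent $t$} if $\alpha(G[B_r(v)])\le(2r+1)^t$ for all $v$ and $r$. Both properties pass to induced subgraphs.

\section{Warm-ups}\label{sec:warm}
\subsection{Basics}
The facts in this subsection are known, and we include their short proofs.

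\begin{prop}\label{prop:basic}\
\begin{enumerate}
\item[\textup{(1)}] For nonnegative vertex weights $w$, some member of a cover of ratio $k$ has weight at least $w(V(G))/k$. In particular, $|S|\le k\,\alpha(G[S])$ for all $S\subseteq V(G)$, and $|N^-(v)|\le dk$ in a $d$-sparse order.
\item[\textup{(2)}] For fixed $d$, a $d$-sparse order can be found in polynomial time whenever one exists. Greedy coloring along it uses at most $d(\chi(G)-1)+1$ colors.
\item[\textup{(3)}] A unit disk graph has growth exponent $2$. It has a $3$-sparse order in which $|N^-(v)|\le3\omega(G)-3$ for all $v$.
\item[\textup{(4)}] A disk graph has a $5$-sparse order.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), average over the members of the cover, and then take $w$ to be the indicator of $S$.

For (2), every nonempty induced subgraph has a vertex whose neighborhood contains no independent set of size $d+1$. Find one by exhaustive search, put it last, and repeat. In the resulting order, a vertex has at most $d$ earlier neighbors in each of the other classes of an optimal coloring.

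For (3), the disks of radius $1/2$ about the points of an independent subset of $B_r(v)$ are disjoint and lie in a disk of radius $r+1/2$. Comparing areas gives the growth bound. Now order the points from left to right. Then $N^-(v)$ lies in a half-disk of radius $1$ centered at $v$. This half-disk is the union of three sectors of diameter $1$, each containing $v$.

For (4), order the disks by nonincreasing radius. If two disjoint earlier disks meet $v$, then the segment between their centers is the strictly longest side of the triangle formed by the three centers. It therefore subtends an angle greater than $\pi/3$ at the center of $v$. This is the argument of~\cite[Claim~3.4]{CHRX}.
\end{proof}

\begin{lemma}[Nieberg, Hurink and Kern~\cite{NHK}]\label{lem:mwis}
Fix $t$ and $\eta>0$. In a graph with growth exponent $t$ and positive vertex weights, an independent set of at least $1-\eta$ times the maximum weight can be found in polynomial time.
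\end{lemma}
\begin{proof}
Let $v$ be a heaviest vertex, and let $a_r$ be the maximum weight of an independent subset of $B_r(v)$. Since $a_r\le(2r+1)^ta_0$, the least $r$ with $a_{r+1}\le(1+\eta)a_r$ is bounded in terms of $t$ and $\eta$. The independent sets involved have bounded size, so exhaustive search finds this $r$ and an optimal set in $B_r(v)$. Keep that set, delete $B_{r+1}(v)$, and repeat. Each step gains $a_r$ and lowers the optimum by at most $(1+\eta)a_r$.
\end{proof}

Next we select the greedy sequence of independent sets. The analysis is the usual one for multiplicative weights~\cite{PST}.

\begin{lemma}\label{lem:cover}
Fix a rational $\eta\in(0,1/3)$. Suppose that, for any positive weights on $G$, we can find in polynomial time an independent set of at least $1-\eta$ times the maximum weight. Then we can find in polynomial time a cover of ratio $k\le\chi_f(G)/(1-3\eta)$.
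\end{lemma}
\begin{proof}
Assume that $n=|V(G)|\ge2$, and let $N=\lceil\eta^{-2}n\ln n\rceil$. Start with all weights equal to $1$. In each of $N$ steps, select an independent set as in the hypothesis and multiply the weights of its vertices by $1-\eta$. By Proposition~\ref{prop:basic}(1), a step multiplies the total weight by at most $1-\eta(1-\eta)/\chi_f$. If a vertex is selected $b$ times, then
\[
(1-\eta)^b\le n\exp\bigl(-\eta(1-\eta)N/\chi_f\bigr).
\]
Since $-\ln(1-\eta)\le\eta/(1-\eta)$ and $\chi_f\le n$, we obtain
\[
b\ge(1-\eta)^2\frac N{\chi_f}-\frac{\ln n}\eta\ge(1-3\eta)\frac N{\chi_f}.
\]
Take $k=N/b$ for the least such $b$.
\end{proof}

\subsection{Two color classes at a time: Proof of Theorem~\ref{thm:disk}(1)}
Two independent sets $I,J$ of a disk graph span at most $5|I\triangle J|$ edges by~\cite[Lemma~3.3]{CHRX}. We need the sharper, well-known fact that they induce a planar graph; compare~\cite{CH}.

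\begin{lemma}\label{lem:planar}
If $I$ and $J$ are disjoint independent sets of a disk graph $G$, then $G[I\cup J]$ is planar.
\end{lemma}
\begin{proof}
Enlarge the disks slightly and then perturb their centers. This puts the centers in general position without changing the graph. Identify each disk $a$ with its center, write $r_a$ for its radius, and draw the edges as segments. If edges $ab$ and $a'b'$ cross, where $a,a'\in I$ and $b,b'\in J$, then
\[
|aa'|+|bb'|\le|ab|+|a'b'|\le r_a+r_b+r_{a'}+r_{b'}.
\]
This is impossible, because $|aa'|>r_a+r_{a'}$ and $|bb'|>r_b+r_{b'}$.
\end{proof}

We now sum over pairs of color classes, as Markossian, Gasparian and Reed~\cite{MGR} did for even-hole-free graphs. Let $H$ be a nonempty induced subgraph of $G$. Partition it into $\chi=\chi(G)\ge2$ independent sets $V_1,\dots,V_\chi$, some possibly empty. A nonempty planar bipartite graph has fewer than twice as many edges as vertices, so
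\[
e(H)<\sum_{i<j}2(|V_i|+|V_j|)=2(\chi-1)|V(H)|.
\]
Hence $H$ has a vertex of degree at most $4\chi-5$. Repeatedly deleting a vertex of minimum degree, and coloring greedily in the reverse order, uses at most $4\chi-4$ colors.\qed

\section{A general framework for graphs with a sparse order}\label{sec:frame}
\subsection{The rounding theorem}

\begin{theorem}\label{thm:frame}
Fix positive integers $d,t$ and a real $\varepsilon>0$. Let $G$ be a graph with $n\ge2$ vertices, given with a $d$-sparse order and a cover of ratio $k$. Suppose that $|N^-(v)|\le D$ for all $v$, where $k\le D\le dk$. Then $G$ can be colored in deterministic polynomial time with at most
\begin{enumerate}
\item[\textup{(1)}] $k\bigl(1+\ln\frac Dk\bigr)+O_d(\sqrt{k\log n})$ colors;
\item[\textup{(2)}] $k\bigl(1+\ln\frac Dk\bigr)+\varepsilon k+O_{d,t,\varepsilon}(1)$ colors, provided that $G$ has growth exponent $t$.
\end{enumerate}
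\end{theorem}

The first lemma makes the number of uncolored earlier neighbors decrease at all vertices simultaneously.

\begin{lemma}\label{lem:thin}
Let $H$ be a graph with $h\ge1$ vertices, a $d$-sparse order and a cover of ratio $k$. Let $U\subseteq V(H)$, and let $m$ be a positive integer. In time polynomial in $m$ and the input, one can choose $m$ members of the cover, with repetitions allowed, such that the set $U'$ of vertices of $U$ lying in none of them satisfies
\[
|N^-(v)\cap U'|\le e^{-m/k}\,|N^-(v)\cap U|+d\sqrt{m\ln(2h)}\qquad\text{for all }v\in V(H).
\]
\end{lemma}
\begin{proof}
We may assume that $H$ has an edge, so that $k\ge2$. Choose the members one at a time. Let $X_i(v)$ count the vertices of $N^-(v)\cap U$ outside the first $i$ members. Put $\lambda=\sqrt{8\ln(2h)/(md^2)}$ and
\[
Y_i(v)=\Bigl(1-\frac1k\Bigr)^{m-i}X_i(v)-\Bigl(1-\frac1k\Bigr)^mX_0(v),\qquad
\Phi_i=\sum_v e^{\lambda Y_i(v)}.
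\]
Then $\Phi_0=h$.

Fix the first $i$ members, and suppose for the moment that the next one is uniformly random. It contains any given vertex with probability at least $1/k$, so $\mathbb E\,Y_{i+1}(v)\le Y_i(v)$. It contains at most $d$ vertices of $N^-(v)$, so $Y_{i+1}(v)$ takes values in an interval of length $d$. Hoeffding's lemma states that such a variable $Y$ satisfies $\mathbb E\,e^{\lambda Y}\le e^{\lambda\mathbb EY+\lambda^2d^2/8}$. Hence
\[
\mathbb E\,\Phi_{i+1}\le e^{\lambda^2d^2/8}\,\Phi_i.
\]

The algorithm tries every member and takes one that minimizes $\Phi_{i+1}$ up to a factor $2^{1/m}$, for which polynomial precision suffices. At the end, every $v$ satisfies
\[
e^{\lambda Y_m(v)}\le\Phi_m\le2h\,e^{m\lambda^2d^2/8}=(2h)^2 .
\]
Thus $Y_m(v)\le d\sqrt{m\ln(2h)/2}$, which implies the stated bound.
\end{proof}

To remove the dependence on $n$, we apply Lemma~\ref{lem:thin} inside small clusters and glue together the independent sets chosen in different clusters.

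\begin{lemma}\label{lem:clusters}
For all $t$ and $\eta>0$ there are integers $R,T$ with the following property. Given a graph with growth exponent $t$, one can find in polynomial time families $\mathcal P_1,\dots,\mathcal P_T$ of vertex sets such that
\begin{enumerate}
\item[\textup{(1)}] the members of each family are pairwise anticomplete, and each lies in a ball of radius $R$;
\item[\textup{(2)}] for every vertex $v$, at least $(1-\eta)T$ of the families have a member containing $N[v]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an integer $Q\ge2$, and then an integer $R\ge2$, such that
\[
\frac3Q+(2R+3)^t\Bigl(1-\frac1Q\Bigr)^R\le\eta.
\]
Take a maximal independent set, order it arbitrarily, and call its vertices \emph{centers}. A ball of radius $2R+2$ contains at most $L=(4R+5)^t$ centers. We can therefore label the centers greedily with $L$ labels so that centers at distance at most $2R+2$ have different labels.

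For each label, independently, let $g$ be the time of the first success in a sequence of trials with success probability $1/Q$. For every center $z$ with this label, put $g_z=g$ and $r_z=\min\{g,R\}$. Define
\[
C_z=\{u:\ \dist(z,u)<r_z,\ \text{ and }\dist(z',u)>r_{z'}\text{ for every center }z'\text{ before }z\}.
\]
If $u\in C_z$, then $N[u]\subseteq B_{r_z}(z)$, so $N[u]$ misses every later set. Thus the nonempty sets $C_z$ satisfy (1).

\begin{claim}
For every vertex $v$, with probability at least $1-\eta$ some $C_z$ contains $N[v]$.
\end{claim}
\begin{poc}
There are at most $(2R+3)^t$ centers in $B_{R+1}(v)$. Their labels are distinct, so their variables $g_z$ are independent. Let $z$ be the first of them with $g_z\ge\dist(z,v)-1$. It exists because $N[v]$ contains a center. Condition on the identity of $z$. The geometric distribution is memoryless, so $g_z\le\dist(z,v)+1$ has probability at most $3/Q$. Also, the unconditional probability that $g_{z'}>R$ for some center $z'\in B_{R+1}(v)$ is at most $(2R+3)^t(1-1/Q)^R$.

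Suppose that neither event occurs. Then $r_z\ge\dist(z,v)+2$. Every earlier center $z'$ satisfies $r_{z'}<\dist(z',v)-1$: this follows from the choice of $z$ if $z'\in B_{R+1}(v)$, and from $r_{z'}\le R$ otherwise. Hence $N[v]\subseteq C_z$.
\end{poc}

The radii are determined by the first $R-1$ trials for each label. They can therefore be generated from a uniform sample space of size $T=Q^{(R-1)L}$. List the family arising from each sample point. The claim then gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
If $D=k$, greedy coloring suffices, so assume that $D>k$. In both parts we first remove some independent sets, giving each its own color. We then color the remaining vertices greedily with new colors. The second step takes at most $X+1$ colors if every vertex has at most $X$ earlier neighbors remaining.

For (1), apply Lemma~\ref{lem:thin} to $G$ with $U=V(G)$ and $m=\lceil k\ln(D/k)\rceil=O_d(k)$. Since $e^{-m/k}D\le k$, the total number of colors is at most $m+k+d\sqrt{m\ln(2n)}+1$.

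For (2), choose $\eta\in(0,1/2)$ with $2\eta\ln d\le\varepsilon/2$, and take $\mathcal P_1,\dots,\mathcal P_T$ from Lemma~\ref{lem:clusters}. By Proposition~\ref{prop:basic}(1), every member of these families has at most $(2R+1)^tk$ vertices. Put
\[
m=\left\lceil\frac{k\ln(D/k)}{(1-\eta)T}\right\rceil,\qquad
E=d\sqrt{m\ln\bigl(2(2R+1)^tk\bigr)}.
\]

We run $T$ phases. Let $U$ be the set of uncolored vertices at the start of phase $j$. For each $C\in\mathcal P_j$, restrict the order and the cover to $C$, and apply Lemma~\ref{lem:thin} to $G[C]$ and $U\cap C$. For $1\le i\le m$, take the union over all $C\in\mathcal P_j$ of the $i$-th set chosen in $C$. This union is independent, because the members of $\mathcal P_j$ are pairwise anticomplete. Give its uncolored vertices a new color. Thus each phase uses at most $m$ colors.

Fix a vertex $v$, and let $X$ be the current number of its uncolored earlier neighbors. Initially $X\le D$, and $X$ never increases. In a phase where $N[v]$ lies in a member of the family, $X$ drops to at most $e^{-m/k}X+E$. There are at least $(1-\eta)T$ such phases, so in the end
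\[
X\le De^{-(1-\eta)Tm/k}+TE\le k+TE.
\]
Using $1/(1-\eta)\le1+2\eta$ and $D\le dk$, the total number of colors is at most
\[
Tm+k+TE+1\le k\Bigl(1+\ln\frac Dk\Bigr)+\frac{\varepsilon k}2+T+TE+1.
\]
Here $R$ and $T$ depend only on $d,t,\varepsilon$. Hence $TE=O(\sqrt{k\log(2k)})\le\varepsilon k/2+O(1)$, and (2) follows.
\end{proof}

\subsection{Unit disk graphs: Proof of Theorem~\ref{thm:approx}}
By Proposition~\ref{prop:basic}, $G$ has growth exponent $2$, and a $3$-sparse order can be computed from the graph alone. For any fixed $\varepsilon'>0$, Lemmas~\ref{lem:mwis} and~\ref{lem:cover} provide a cover of ratio $k\le(1+\varepsilon')\chi_f(G)$. Apply Theorem~\ref{thm:frame}(2) with $d=3$ and $D=3k$, as Proposition~\ref{prop:basic}(1) allows. This uses at most $(1+\ln3+\varepsilon')k+O(1)$ colors, which proves the first assertion when $\varepsilon'$ is small enough.

In particular, we can color $G$ with at most $2.1\chi+C$ colors for some constant $C\ge1$. Proposition~\ref{prop:basic}(2) gives another coloring with at most $3\chi-2$ colors. Return the better of the two. If $\chi\ge2C$, the first uses at most $2.6\chi$ colors. Otherwise the second uses at most $(3-1/C)\chi$ colors. We may therefore take $\delta=\min\{0.4,1/C\}$.\qed

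\subsection{The clique number: Proof of Theorem~\ref{thm:omega}}
Put $c=1+2/\sqrt3$.

\begin{lemma}[Gerke and McDiarmid~\cite{GM}]\label{lem:GM}
Every unit disk graph satisfies $\chi_f\le c\,\omega$.
\end{lemma}
\begin{proof}
In a horizontal strip of height $\sqrt3/2$, nonadjacent points differ by more than $1/2$ in their first coordinate. Hence the relation ``nonadjacent to and left of'' is a partial order whose antichains are cliques. By Dilworth's theorem, the points in the strip can be colored with $\omega$ colors.

Take a periodic family of half-open strips of this height, separated by gaps of height $1$, and shift it vertically at random. Points in different strips are nonadjacent, so $\omega$ colors suffice for all the strips together. A uniformly random color class contains any given vertex with probability $1/(c\omega)$.
\end{proof}

Take a cover of ratio $k=\chi_f(G)$, the order from Proposition~\ref{prop:basic}(3), and $D=3\omega$. Since $\omega\le k\le c\omega$, we have $k\le D\le3k$. The function $x\mapsto x(1+\ln(D/x))$ is increasing on $(0,D]$, so Theorem~\ref{thm:frame}(2) gives
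\[
\chi(G)\le c\Bigl(1+\ln\frac3c+\varepsilon\Bigr)\omega+O_\varepsilon(1).
\]
As $c(1+\ln(3/c))=2.8678\ldots$, the first assertion follows. The second follows from it when $\omega$ is large, and from $\chi\le3\omega-2$ otherwise.\qed

\subsection{Disk graphs: Proof of Theorem~\ref{thm:disk}(2)}
Erlebach, Jansen and Seidel~\cite{EJS} gave a polynomial-time approximation scheme for the maximum weight independent set of a disk graph whose disks are given. Lemma~\ref{lem:cover} turns it into a cover of ratio $k\le(1+\varepsilon)\chi(G)$. Apply Theorem~\ref{thm:frame}(1) with $d=5$ and $D=5k$. The number of colors is at most
\[
(1+\ln5)k+O(\sqrt{k\log n})\le(1+\ln5+\varepsilon)k+O_\varepsilon(\log n).
\]
Since $1+\ln5<2.61$, a sufficiently small $\varepsilon$ completes the proof.\qed

\section{Hardness: Proof of Theorem~\ref{thm:hard}}\label{sec:hard}
\subsection{Warm-up: Packing tours in a layered network}
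A \emph{network} is a directed multigraph whose nodes are partitioned into layers $L_0,\dots,L_{12}$, with indices taken modulo $13$. We require that every arc goes from some $L_i$ to $L_{i+1}$, and that every node has equal indegree and outdegree. The number of arcs leaving a layer is then the same for all layers, and we call it the \emph{width}. A \emph{tour} is a directed cycle of length $13$.

We start from the following form of the PCP theorem.

\begin{theorem}[Feige~\cite{Fei}]\label{thm:feige}
Consider CNF formulas in which every clause involves exactly three distinct variables and every variable occurs in exactly five clauses. For some $\sigma>0$, it is NP-hard to distinguish satisfiable formulas from those in which every assignment violates at least a $\sigma$-fraction of the clauses.
\end{theorem}

\begin{lemma}\label{lem:tours}
For some $\beta>0$ the following is NP-hard, even when $K$ exceeds any fixed bound: given a network of width $K$, decide whether it has $K$ arc-disjoint tours or fewer than $(1-\beta)K$, under the promise that one of the two holds.
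\end{lemma}
\begin{proof}
Take a formula as in Theorem~\ref{thm:feige}, with $M$ clauses. Each variable owns two tours, one for each of its literals. Each clause owns three tours, one for each literal it contains. Call these tours \emph{routes}. They are disjoint except for the following identifications of arcs, together with their ends.
\begin{itemize}
\item The routes of one owner $x$ share their arc from $L_0$ to $L_1$ and their arc from $L_{12}$ to $L_0$. Let $s_x$ be their common node in $L_0$.
\item Suppose that $C$ is the $j$-th clause containing a given variable, where $1\le j\le5$, and that the variable occurs in $C$ as the literal $\ell$. Then the route of $C$ for $\ell$ and the route of the variable for $\ell$ share their arc from $L_{2j}$ to $L_{2j+1}$.
\end{itemize}
Each $s_x$ has indegree and outdegree $1$. To balance the other nodes, add a node $o$ to $L_0$. For each unit of excess outdegree at a node $v\in L_i$, add a path of length $i$ from $o$ to $v$. For each unit of excess indegree, add a path of length $13-i$ from $v$ to $o$. All internal nodes of these paths are new. Every node other than $o$ is now balanced, and hence so is $o$. The width satisfies $M\le K=O(M)$.

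Suppose that the formula is satisfiable. For each variable take the route of its false literal, and for each clause take the route of a true literal. These tours are arc-disjoint. After their removal all nodes are still balanced, and $o$ is the only node of $L_0$ that has arcs. The remaining arcs therefore split into tours through $o$. This gives $K$ arc-disjoint tours.

Conversely, suppose that there are $K-y$ arc-disjoint tours. Each uses exactly one arc leaving $L_0$, so they miss at most $y$ of the nodes $s_x$. A tour through the node of a variable is one of its two routes. Indeed, a walk that leaves these routes next reaches $L_0$ at $o$ or at the node of a clause. Make the literal of this route false, and assign missed variables arbitrarily.

A tour through the node of a clause cannot enter an added path. It must therefore use the arc that one of the routes of this clause shares with the route of a literal $\ell$. If the variable of $\ell$ is not missed, then its tour is its other route, and $\ell$ is true. Hence at most $5y$ clauses are violated. Since $K=O(M)$, we can choose $\beta>0$ with $5\beta K<\sigma M$ for all formulas. Finally $K\ge M$, so a bound on $K$ leaves only formulas of bounded size.
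\end{proof}

\subsection{From tours to color classes}
We represent each layer by a closed curve. Let $Q_0$ be the boundary of $[12,102]\times[-6,6]$. For $1\le i\le12$, let $Q_i$ be the boundary of $[8i,8i+10]\times[-h_i,h_i]$, where $h_i=2$ for odd $i$ and $h_i=4$ for even $i$. Two of these curves meet only if their indices are consecutive modulo $13$. In that case they cross at right angles at exactly two points, neither of which is a corner.

Let $F$ be the set of integer points on the curves. Its size is an absolute constant. All corners have even coordinates, so two points of $F$ at distance $1$ are consecutive on one of the curves. All other pairs are at distance at least $\sqrt2$.

Orient each $Q_i$ clockwise. For $P\in F\cap Q_i$, let $f_i(P)$ be the unit direction of $Q_i$ at $P$. At a corner, let $f_i(P)$ instead be the sum of the incoming and outgoing unit directions.

Take a network of width $K$, number its nodes $1,\dots,n$, and put $\theta=1/(10n^2)$. Near each $P\in F$ we place a \emph{cluster} of $K$ points, as follows.
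\begin{itemize}
\item Suppose that $P$ lies on $Q_i$ only. For each arc $(a,b)$ from $L_i$ to $L_{i+1}$, place a point at $P+\theta a f_i(P)$. Its \emph{$i$-value} is $a$.
\item Suppose that $P$ lies on $Q_i$ and $Q_{i+1}$. For each arc $(a,b)$ from $L_i$ to $L_{i+1}$, place a point at $P+\theta af_i(P)+\theta bf_{i+1}(P)$. Its $i$-value is $a$ and its $(i+1)$-value is $b$.
\end{itemize}
Join two points if their distance is at most $1-\theta/2$, and call the resulting unit disk graph $G$. All comparisons with this threshold below are strict, so coincident points can be separated by a small perturbation.

Every point lies within $2\theta n\le0.2$ of its element of $F$. Hence each cluster is a clique, and two clusters are anticomplete unless their elements of $F$ are consecutive on a curve.

\begin{claim}\label{cl:order}
Let $P'$ follow $P$ on $Q_i$. A point near $P$ with $i$-value $a$ and a point near $P'$ with $i$-value $a'$ are nonadjacent if and only if $a\le a'$.
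\end{claim}
\begin{poc}
Let $u=P'-P$. Both $f_i(P)$ and $f_i(P')$ have inner product $1$ with $u$, and at a crossing the direction of the other curve is orthogonal to $u$. So the difference of the two points has component $1+\theta(a'-a)\ge1/2$ along $u$. Its orthogonal component has absolute value at most $2\theta n$.

If $a\le a'$, the distance is at least $1$. If $a>a'$, the inequality $\sqrt{x^2+y^2}\le x+y^2$ for $x\ge1/2$ bounds the distance by
\[
1-\theta+4\theta^2n^2=1-0.6\,\theta<1-\theta/2.\qedhere
\]
\end{poc}

Suppose that the network has $K$ arc-disjoint tours. They partition its arcs, so we can color each point by the tour containing its arc. Within a color class, all $i$-values equal the node of that tour in $L_i$. By Claim~\ref{cl:order} the coloring is proper, and hence $\chi(G)=K$.

Conversely, suppose that $G$ has a proper coloring with at most $(1+\gamma)K$ colors. At least $K$ colors are used, and each cluster misses at most $\gamma K$ of them. So at least $(1-|F|\gamma)K$ colors occur in every cluster.

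Consider such a color. By Claim~\ref{cl:order}, its $i$-values never decrease along the closed curve $Q_i$. They are therefore all equal to one node $a_i\in L_i$. For each $i$, fix one crossing of $Q_i$ and $Q_{i+1}$, the same for all colors. The point of our color at this crossing comes from an arc $(a_i,a_{i+1})$, and these $13$ arcs form a tour. Different colors use different points, so their tours are arc-disjoint.

Taking $\gamma=\beta/|F|$, we obtain at least $(1-\beta)K$ arc-disjoint tours. Theorem~\ref{thm:hard} now follows from Lemma~\ref{lem:tours}.\qed

\section{Concluding remarks}\label{sec:end}
Assuming $\mathrm P\ne\mathrm{NP}$, the best asymptotic approximation ratio for coloring unit disk graphs is greater than $1$ and at most $1+\ln3$. The upper bound uses the geometry only through a sparse order and the growth exponent, so it extends to other classes.

\subsection{Other shapes and higher dimensions}
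Intersection graphs of unit balls in $\mathbb R^t$ have growth exponent $t$, by comparing volumes. In particular, every order on them is $3^t$-sparse. Intersection graphs of axis-parallel unit squares have growth exponent $2$. Their left-to-right order is $2$-sparse, since every earlier neighbor of a square contains one of its two left corners. The proof of Theorem~\ref{thm:approx} therefore gives the following.

\begin{prop}
Fix $t$ and $\varepsilon>0$. In polynomial time, intersection graphs of unit balls in $\mathbb R^t$ can be colored with $(1+t\ln3+\varepsilon)\chi+O(1)$ colors, and those of axis-parallel unit squares with $(1+\ln2+\varepsilon)\chi+O(1)$ colors.
\end{prop}

For balls this ratio is linear in the dimension, whereas the greedy guarantee is exponential.

\subsection{Even-hole-free graphs}
Chudnovsky and Seymour~\cite{CS} proved that every nonempty even-hole-free graph has a vertex whose neighborhood is the union of two cliques. These graphs therefore have $2$-sparse orders, and Theorem~\ref{thm:frame}(1) yields the next bound.

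\begin{prop}
Every even-hole-free graph $G$ with $n\ge2$ vertices satisfies
\[
\chi(G)\le(1+\ln2)\chi_f(G)+O\bigl(\sqrt{\chi_f(G)\log n}\bigr).
\]
\end{prop}

\subsection{Some open problems}
For unit disk graphs of large clique number, the extremal value of $\chi/\omega$ now lies between $3/2$ and $2.87$. It is natural to ask whether the fractional bound can be matched.

\begin{problem}
Does every unit disk graph satisfy $\chi\le(1+2/\sqrt3+o(1))\,\omega$ as $\omega\to\infty$?
\end{problem}

General disk graphs have no bounded growth exponent, so Lemma~\ref{lem:clusters} does not apply to them.

\begin{problem}
Can the term $O(\log n)$ in Theorem~\ref{thm:disk}\textup{(2)} be replaced by a constant?
\end{problem}

\end{document}
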